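\documentclass[12pt]{article}

\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{algo}[thm]{Algorithm}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\exc}{\mathbf{e}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\webdist}{\mathrm{webdist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\spr}{\operatorname{spread}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\cross}{\operatorname{cr}}

\title{Large random webs and the Brownian diskoid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The faces of an $\fsl_3$-web form a metric space, in which distance counts
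edges crossed. We find the scaling limit of this space for a uniformly
random non-elliptic web with $N$ boundary vertices. The limit does not
depend on the boundary orientations, and is built from the eigenvalues of a
$3\times3$ Hermitian Brownian bridge. For $\fsl_2$ the corresponding limit
is a tree. For $\fsl_3$ it is a topological disk, flat on a dense open set,
whose boundary has Hausdorff dimension $2$. We show that a typical web has
$(\sqrt3/\pi+o(1))N\log N$ vertices. We also find the limit of
mirror-symmetrical webs, and compute its width by folding tableaux. The
main tool is a closed formula for the distance between any two faces of a
web.
\end{abstract}

\section{Introduction}

Webs are planar graphs that encode invariant tensors. Kuperberg \cite{Kup}
showed that in rank at most $2$ the non-elliptic webs form a basis of each
invariant space. For $\fsl_2$ and $\fsl_3$, basis webs correspond to
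rectangular standard Young tableaux with two and three rows, and the
correspondence turns promotion into rotation \cite{PPR} and evacuation into
reflection \cite{PP}. This correspondence is metric in nature. The tableau
of a web records how far each boundary face is from the outer face
\cite{KK}. Purbhoo and Wu \cite{PW} found that folding the tableau of a
symmetrical web gives the distances from the boundary faces to their mirror
images. In this paper we compute all the distances in a web, and use them
to determine what a typical large web looks like.

For $\fsl_2$ the answer is classical. The faces of a web are the vertices
of a plane tree, and a uniform plane tree converges after rescaling to the
continuum random tree \cite{Ald}. The dual of a non-elliptic $\fsl_3$-web
is a \emph{diskoid} \cite{FKK}: a triangulated polygon, possibly pinched,
in which each interior vertex has degree at least $6$. So a random web is a
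random non-positively curved surface with a given perimeter $N$. Such a
surface can be tree-like, with area of order $N$, or it can be a flat
region with area of order $N^2$. We will see that a typical one is neither.

To describe the limit, give the space of traceless Hermitian $3\times3$
matrices the inner product $\tr(AB)$, and let $(H_t)_{0\le t\le1}$ be a
standard Brownian bridge in this space, from $0$ to $0$. If
$\lambda_1(t)\ge\lambda_2(t)\ge\lambda_3(t)$ are the eigenvalues of $H_t$,
put
\[
 \exc(t)=\big(\lambda_1(t)-\lambda_2(t),\ \lambda_2(t)-\lambda_3(t)\big).
\]
In Section~\ref{sec:dist} we attach a compact metric space $\cK(g)$ to
every continuous path $g=(g_1,g_2):[0,1]\to[0,\infty)^2$ with
$g(0)=g(1)=0$. Its points are the subintervals of $[0,1]$, modulo an
explicit pseudo-metric $D_g$. The one-point intervals form its
\emph{boundary loop}. Writing $|y|=y_1+y_2$, the distance between boundary
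points $s\le t$ is
\begin{equation}\label{eq:boundary}
\begin{split}
 D_g(s,t)=|g(s)|+|g(t)|
 &-\min_{s\le u\le v\le t}\big(g_1(u)+g_2(v)\big)\\
 &-\min_{s\le u\le v\le t}\big(g_2(u)+g_1(v)\big).
\end{split}
\end{equation}
We call $\cK(\exc)$ the \emph{Brownian diskoid}.

From now on, ``web'' means non-elliptic $\fsl_3$-web. The \emph{boundary}
of a web is the word $\sigma\in\{+,-\}^N$ that tells which boundary
vertices are sources and which are sinks. It is \emph{admissible} if the
numbers of the two signs agree modulo $3$. We write $\cF(W)$ for the set of
faces of $W$, with the distance $\webdist$ that counts edges crossed, and
$B_0,B_1,\dots,B_N=B_0$ for the boundary faces.

\begin{thm}\label{thm:limit}
Take any sequence of admissible boundaries whose lengths $N$ tend to
infinity, and let $W_N$ be uniformly random among the webs with the given
boundary. Then
\[
 \Big(\cF(W_N),\ \sqrt{3/N}\;\webdist\Big)\longrightarrow\cK(\exc)
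\]
in law, for the Gromov--Hausdorff topology. Jointly,
$\sqrt{3/N}\,\webdist(B_{\lfloor Ns\rfloor},B_{\lfloor Nt\rfloor})$
converges to $D_\exc(s,t)$, uniformly in $s$ and $t$.
\end{thm}

Our second result describes the limit. It is not a tree, and it is also
different from the Brownian disk of the theory of planar maps, which has
dimension $4$ \cite{BM}. The \emph{hexagonal plane} is $\R^2$ with the norm
$\max\{|y_1|,|y_2|,|y_1+y_2|\}$.

\begin{thm}\label{thm:disk}
Almost surely, the Brownian diskoid has the following properties.
\begin{enumerate}
\item[(i)] It is homeomorphic to a closed disk, bounded by its boundary
loop.
\item[(ii)] It has a dense open subset that is locally isometric to the
hexagonal plane.
\item[(iii)] Both the disk and its boundary have Hausdorff dimension $2$.
\end{enumerate}
Moreover, the law of $(D_\exc(s,t))_{s,t\in\R/\Z}$ is invariant under
rotations and reflections of $\R/\Z$.
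\end{thm}

A flat disk of diameter $\sqrt N$ has area of order $N$. A random web is
larger than this by a logarithmic factor, because each scale contributes
equally to its area. For a Hermitian matrix $A$, let $\spr(A)$ be the
largest eigenvalue minus the smallest.

\begin{thm}\label{thm:area}
In the setting of Theorem~\ref{thm:limit}, we have, in probability,
\[
 \frac{\#\{\text{vertices of }W_N\}}{N\log N}\longrightarrow
 \frac{\sqrt3}{\pi}\,.
\]
The distance between two independent uniform faces of $W_N$, multiplied by
$\sqrt{3/N}$, converges in law to $\sqrt{\theta(1-\theta)}\,\spr(A)$. Here
$\theta$ is uniform on $[0,1]$, and $A$ is an independent standard Gaussian
traceless Hermitian $3\times3$ matrix.
\end{thm}

Finally, we consider the symmetrical webs of \cite{PW}, which have only
sources on the boundary and are equal to their mirror images. Let
$(\widetilde H_t)_{0\le t\le1/2}$ be a standard Brownian motion in the same
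space of matrices, conditioned so that its block-diagonal part
$\widetilde H^{0}_t$, with blocks of sizes $2$ and $1$, vanishes at time
$\frac12$. Let $\widetilde\exc(t)$ be the pair of eigenvalue gaps of
$\widetilde H_t$. The two gaps are equal at time $\frac12$. We extend
$\widetilde\exc$ to $[0,1]$ by letting $\widetilde\exc(1-t)$ be
$\widetilde\exc(t)$ with its coordinates exchanged.

\begin{thm}\label{thm:sym}
For uniformly random symmetrical webs, with $N$ tending to infinity through
multiples of $6$, the conclusions of Theorem~\ref{thm:limit} hold with
$\widetilde\exc$ in place of $\exc$. The limit $\cK(\widetilde\exc)$ almost
surely has properties (i)--(iii) of Theorem~\ref{thm:disk}. Its width
$\big(D_{\widetilde\exc}(t,1-t)\big)_{0\le t\le1/2}$ has the same law as
$\big(2\spr(\widetilde H^0_t)\big)_{0\le t\le1/2}$.
\end{thm}

The closest earlier work that we know of is by Kogan \cite{Kog}, who uses
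discrete Dirichlet problems to find local statistics of random webs, such
as the frequencies of the different types of faces. We know of no earlier
global limit. The convergence of a random three-row tableau to $\exc$ is an
instance of the invariance principle for walks in cones \cite{DW}, and the
same limit governs bipolar-oriented triangulations \cite{KMSW}. We need
this convergence for arbitrary boundaries and for symmetrical tableaux, so
we include a proof by characters, in the spirit of \cite{Bia,Kup2}.
Formula \eqref{eq:boundary} is a form of the Pitman transform of
\cite{BBO}. The lower bound in our distance formula adapts an argument of
\cite{PW}. The space $\cK(g)$ is modelled on Guirardel's core of a product
of two trees \cite{Gui}, and our use of Moore's theorem follows Le Gall and
Paulin \cite{LP}.

\section{Webs and walks}\label{sec:webs}

In this section we recall how webs are encoded by lattice walks, in a form
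that suits the computation of distances.

\begin{defn}
A \emph{web} with boundary $\sigma\in\{+,-\}^N$ is a directed graph drawn
in the upper half-plane, up to isotopy. It has $N$ vertices of degree $1$
on the boundary line, and the $j$th of these is a source if $\sigma_j=+$
and a sink if $\sigma_j=-$. Every other vertex is a source or a sink of
degree $3$. There are no closed loops, and each face that does not meet the
boundary line has at least six sides.
\end{defn}

The face between the $j$th and $(j+1)$st boundary vertices is $B_j$, and
the unbounded face is $B_0=B_N$.

Let $\Sigma_+=\{(1,0),(-1,1),(0,-1)\}$ and $\Sigma_-=-\Sigma_+$. A
\emph{$\sigma$-walk} is a sequence $x(0),\dots,x(N)$ in $\Z_{\ge0}^2$ with
$x(0)=0$ and $x(j)-x(j-1)\in\Sigma_{\sigma_j}$. It is a
\emph{$\sigma$-excursion} if $x(N)=0$. When all signs are $+$, an excursion
is the same as a standard Young tableau with three equal rows: the three
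steps of $\Sigma_+$ say that $j$ lies in row $1$, $2$ or $3$.

Identify $\Z_{\ge0}^2$ with the dominant weights of $G=SU(3)$. Let $V_+$ be
the standard representation, $V_-$ its dual, and
$V_\sigma=V_{\sigma_1}\otimes\dots\otimes V_{\sigma_N}$. Decomposing one
factor at a time gives
\begin{equation}\label{eq:decomp}
 V_\sigma=\bigoplus_x V_x,\qquad V_x\cong V_{x(N)},
\end{equation}
where $x$ runs over the $\sigma$-walks. For the action of $G$ on the first
$k$ factors, $V_x$ lies in the isotypic component of type $x(k)$. By
\cite{Kup}, the number of webs with boundary $\sigma$ is $\dim V_\sigma^G$,
which is the number of $\sigma$-excursions.

An \emph{axis path} is a sequence $z$ in $\Z_{\ge0}^2$, from $0$ to $0$,
with steps $\pm e_1$ and $\pm e_2$. Place its $k$th step at the point
$k-\frac12$ of the boundary line. Match each step $e_i$ with the first
later step that returns $z_i$ to its previous value. The interval between
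two matched steps is an \emph{arc of colour $i$}. Arcs of one colour are
nested or disjoint, and the integer $t$ lies in exactly $z_i(t)$ arcs of
colour $i$.

We draw each arc as a tent, with sides of slopes $\pm1$. We also identify
any interval $I$ with the apex of the tent over it. Then $I$ lies under the
arc $\alpha$ if and only if $I\subset\alpha$. Two arcs cross if and only if
they meet and are not nested, and their crossing point is then
$\alpha\cap\beta$.

Direct the arcs of colour $1$ to the right, and those of colour $2$ to the
left. At each crossing, join the two incoming strands to a new sink, join
the two outgoing strands to a new source, and connect these two vertices by
an edge. Call the result $\widehat W_z$. Its faces are the regions cut out
by the arcs. Two faces are adjacent in exactly two situations:
\begin{itemize}
\item they share a segment of an arc;
\item they are the two regions at a crossing that lie under just one of the
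two arcs.
\end{itemize}

A \emph{fork} is a pair of consecutive boundary vertices with a common
neighbour. To \emph{remove} it, we delete the pair and move the neighbour
to the boundary line.

\begin{algo}\label{alg}
{\it The web of a $\sigma$-excursion.}

\medskip\noindent{\tt Input:} A $\sigma$-excursion $x$.

\medskip\noindent{\tt Step 1:} Split each step from $\Sigma_-$ into two
steps from $\Sigma_+$, in the order shown:
\[
 (0,1)=(1,0)+(-1,1),\quad (1,-1)=(1,0)+(0,-1),\quad
 (-1,0)=(-1,1)+(0,-1).
\]

\noindent{\tt Step 2:} Split each step $(-1,1)$ into $e_2$ followed by
$-e_1$. This gives an axis path $z$.

\medskip\noindent{\tt Step 3:} In $\widehat W_z$, remove the fork at each
pair of steps created in Step 2. Then remove the fork at each pair created
in Step 1.

\medskip\noindent{\tt Output:} The resulting graph $W$.
\end{algo}

For boundaries with only plus signs, this is Tymoczko's algorithm
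\cite{Tym}. The use of forks for other boundaries is as in \cite{Rus}.

\begin{prop}\label{prop:bij}
Algorithm~\ref{alg} is a bijection from $\sigma$-excursions to webs with
boundary $\sigma$. The space $\cF(W)$ embeds isometrically in
$\cF(\widehat W_z)$, and each face of $\widehat W_z$ is within distance $2$
of its image.
\end{prop}

\begin{proof}
Suppose first that all signs are $+$. Our arcs are those of the m-diagram
of \cite{Tym}, except that two arcs with a common endpoint have been made
to cross next to the boundary. Resolving this crossing and removing the
fork produces the trivalent vertex prescribed in \cite{Tym}. So we have the
bijection proved there.

In general, let $W^+$ be the web of the excursion produced by Step 1. Each
pair created in that step is a fork of $W^+$. Indeed, in the first and
third cases, a short arc joins one boundary vertex of the pair to the sink
adjacent to the other. In the second case, two arcs leave consecutive
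boundary vertices and cross at once. Removing these forks changes no
internal face, so $W$ is a web. Since $W^+$ can be recovered from $W$, the
map is injective. It is bijective because the two sets have the same size.

Removing a fork deletes one face. That face has two neighbours, which are
adjacent to each other, so the other distances do not change. There are two
rounds of removals, and this gives the last assertion.
\end{proof}

\section{Distances between faces}\label{sec:dist}

Let $\Delta$ be the set of closed intervals $[s,t]\subseteq[0,1]$,
including single points. We view $\Delta$ as a triangle in the plane. Write
$I\vee I'$ for the smallest interval containing $I$ and $I'$.

\begin{defn}\label{def:D}
Let $g:[0,1]\to[0,\infty)^2$ be bounded, with $g(0)=g(1)=0$, and let
$m(I)=(\inf_Ig_1,\inf_Ig_2)$. Suppose $I,I'\in\Delta$ have left endpoints
$s\le s'$. Put
\[
 y=m(I),\qquad y'=m(I'),\qquad c=m(I\vee I').
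\]
For $\{i,j\}=\{1,2\}$, let
\[
 M_{ij}=\min\Big\{y_i+c_j,\ \ c_i+y'_j,\ \
 \inf_{s\le u\le v\le s'}\big(g_i(u)+g_j(v)\big)\Big\},
\]
and define
\[
 D_g(I,I')=D_g(I',I)=|y|+|y'|-M_{12}-M_{21}\,.
\]
\end{defn}

If $s'\in I$, the third term in $M_{ij}$ is at least $|y|$ and can be
dropped. This shows that the definition is consistent when $s=s'$. For
one-point intervals, the definition reduces to \eqref{eq:boundary}. Clearly
\begin{equation}\label{eq:lip}
 \sup|D_g-D_{g'}|\le 8\,\sup_{i,t}|g_i(t)-g'_i(t)|\,.
\end{equation}

For an axis path $z$, we define $D_z$ by the same formulas, using integer
times. An interval $I$ with integer endpoints lies in a face $F(I)$ of
$\widehat W_z$. Every face arises in this way, as one sees by rounding the
endpoints of a generic point in it.

\begin{prop}\label{prop:dist}
For every axis path $z$, we have $\webdist(F(I),F(I'))=D_z(I,I')$.
\end{prop}

\begin{proof}
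Let $P_i$ be the set of arcs of colour $i$ that contain $I$ but not $I'$,
and let $Q_i$ be the set of those that contain $I'$ but not $I$. Exactly
$c_i$ arcs of colour $i$ contain both intervals. So $P=P_1\cup P_2$ and
$Q=Q_1\cup Q_2$ satisfy
\[
 |P|+|Q|=|y|+|y'|-2|c|.
\]
Enlarge $I$ to $I\vee I'$ and then shrink it to $I'$, one unit at a time.
Each move crosses at most one arc, and only arcs of $P\cup Q$ are crossed,
once each. Hence
\begin{equation}\label{eq:naive}
 \webdist(F(I),F(I'))\le|P|+|Q|.
\end{equation}
In particular, a face is determined by the set of arcs above it. Note also
that an arc of $P$ and an arc of $Q$ are never nested, so they cross
whenever they meet.

List $P_1$ as $\alpha_1\supset\alpha_2\supset\cdots$ and $Q_2$ as
$\beta_1\supset\beta_2\supset\cdots$, and continue both lists with empty
sets. Define
\[
 \nu_{12}=\min\{p+q : p,q\ge0,\ \alpha_{p+1}\cap\beta_{q+1}=\varnothing\}.
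\]
Define $\nu_{21}$ in the same way from $P_2$ and $Q_1$. We claim that
\begin{equation}\label{eq:nu}
 \nu_{12}=M_{12}-|c|,\qquad \nu_{21}=M_{21}-|c|.
\end{equation}
The choices $(p,q)=(|P_1|,0)$ and $(0,|Q_2|)$ account for the first two
terms of $M_{12}$. Suppose that $\alpha_{p+1}$ and $\beta_{q+1}$ are
non-empty and disjoint. Let $u$ be the integer just after $\alpha_{p+1}$,
and $v$ the integer just before $\beta_{q+1}$. Then $s\le u\le v\le s'$,
with $z_1(u)=c_1+p$ and $z_2(v)=c_2+q$. Conversely, given
$s\le u\le v\le s'$, define $p$ and $q$ by these two equations. Then
$\alpha_{p+1}$ lies to the left of $u$, and $\beta_{q+1}$ lies to the right
of $v$, so they are disjoint. This proves \eqref{eq:nu} for $\nu_{12}$, and
the other case is the same. It remains to show that
\[
 \webdist(F(I),F(I'))=|P|+|Q|-\nu_{12}-\nu_{21}.
\]

For the lower bound, take any sequence of adjacent faces from $F(I)$ to
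$F(I')$. Charge each arc of $P\cup Q$ to the first step that crosses it. A
step is charged at most twice. If it is charged twice, it takes place at a
crossing, where it leaves an arc of $P$ and enters an arc of $Q$ of the
other colour. So these steps give disjoint crossing pairs in
$P_1\times Q_2$ or $P_2\times Q_1$. If $(p,q)$ attains the minimum defining
$\nu_{12}$, every crossing pair in $P_1\times Q_2$ uses one of
$\alpha_1,\dots,\alpha_p,\beta_1,\dots,\beta_q$. Hence at most
$\nu_{12}+\nu_{21}$ steps are charged twice.

For the upper bound, we first show that $\nu_{12}$ or $\nu_{21}$ is zero.
Otherwise some $\alpha\in P_1$ meets some $\beta\in Q_2$, and some
$\beta'\in P_2$ meets some $\alpha'\in Q_1$. Also $\alpha$ meets $\beta'$
in $I$, and $\alpha'$ meets $\beta$ in $I'$. The arcs $\alpha$ and
$\alpha'$ are disjoint, so $\beta$ and $\beta'$ both contain the gap
between them. This is impossible, since $\beta$ and $\beta'$ are disjoint.

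By symmetry between the colours, suppose that $\nu_{21}=0$, and put
$\nu=\nu_{12}$. If $\nu=0$, we are done by \eqref{eq:naive}. Otherwise, by
minimality, $\alpha_{\nu+1-k}$ crosses $\beta_k$ for $k=1,\dots,\nu$. The
other arcs above this crossing are those that contain $\alpha_{\nu+1-k}$
and have colour $1$, and those that contain $\beta_k$ and have colour $2$.
So there are faces $Z_0,\dots,Z_\nu$, where $Z_k$ lies under exactly the
arcs
\[
 \alpha_1,\dots,\alpha_{\nu-k},\qquad \beta_1,\dots,\beta_k,
\]
and the arcs containing $I\vee I'$. The faces $Z_{k-1}$ and $Z_k$ are
adjacent at the $k$th crossing. By \eqref{eq:naive}, $Z_0$ is within
distance $|P|-\nu$ of $F(I)$, and $Z_\nu$ is within distance $|Q|-\nu$ of
$F(I')$. The total is $|P|+|Q|-\nu$.
\end{proof}

\begin{ex}
The running example of \cite{PW} is the tableau whose entries $1,\dots,18$
lie in rows $111122213132223333$. The points inserted in Step 2 of
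Algorithm~\ref{alg} do not affect any minimum, so we may apply
\eqref{eq:boundary} to $x$ itself. We have $x(4)=(4,0)$ and $x(14)=(0,4)$.
Between these times, the two minima are $x_1(7)+x_2(11)=2$ and
$x_2(4)+x_1(14)=0$. Hence $\webdist(B_4,B_{14})=4+4-2-0=6$, which agrees
with the value found in \cite{PW}.
\end{ex}

We now pass to continuous paths. If $\tau$ is a non-decreasing surjection
from $[0,1]$ to the times of an axis path $z$, then
$D_{z\circ\tau}(I,I')=D_z(\tau(I),\tau(I'))$.

\begin{lemma}\label{lem:metric}
Let $g$ be continuous. Then $D_g$ is a continuous pseudo-metric on
$\Delta$, and in the notation of Definition~\ref{def:D},
\begin{equation}\label{eq:bilip}
 \tfrac12\big(|y|+|y'|-2|c|\big)\le D_g(I,I')\le|y|+|y'|-2|c|.
\end{equation}
If $I$ and $I'$ meet, then $D_g(I,I')$ is the distance from $y$ to $y'$ in
the hexagonal plane.
\end{lemma}

\begin{proof}
The path $g$ is a uniform limit of multiples of paths $z\circ\tau$. For
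these, $D$ is a pseudo-metric by Proposition~\ref{prop:dist}. It satisfies
\eqref{eq:bilip} by \eqref{eq:naive}, and because a step between adjacent
faces crosses at most two arcs. Both facts pass to the limit by
\eqref{eq:lip}. Continuity follows from the upper bound and the triangle
inequality.

If $I$ meets $I'$, then $c_i=\min\{y_i,y'_i\}$, and the third term of
$M_{ij}$ can be dropped. Let $\delta=y'-y$. If $\delta_1$ and $\delta_2$
have the same sign, the formula gives the absolute value of
$\delta_1+\delta_2$. If their signs are opposite, it gives the larger of
their absolute values.
\end{proof}

\begin{defn}
For continuous $g$, the \emph{diskoid} $\cK(g)$ is the compact metric space
obtained from $(\Delta,D_g)$ by identifying points at distance zero.
\end{defn}

\section{Random walks in the Weyl chamber}\label{sec:walks}

We treat uniform webs and symmetrical webs together. Let
$G_0=S(U(2)\times U(1))$. The branching rule shows that
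$\dim V_\lambda^{G_0}$ is $1$ if the two coordinates of $\lambda$ are
equal, and $0$ otherwise. We consider two cases.
\begin{itemize}
\item \emph{Uniform case:} $K=G$, $L=N$, and $\sigma$ is admissible of
length $L$.
\item \emph{Symmetrical case:} $K=G_0$, $N$ is a multiple of $6$, $L=N/2$,
and $\sigma$ consists of $L$ plus signs.
\end{itemize}
In both cases, $x$ is uniformly random among the $\sigma$-walks with
$V_{x(L)}^K\ne0$. There are $\dim V_\sigma^K$ such walks. Put $\ell=L/N$,
$n=N/3$ and $d=\dim K$. We identify weights with traceless diagonal
matrices, so that the coordinates of a weight are the gaps between
consecutive diagonal entries. Constants do not depend on $\sigma$, and $N$
is assumed to be large.

\begin{prop}\label{prop:walk}
The walk $x$ has the following properties.
\begin{enumerate}
\item[(i)] $\E\|x(j)-x(i)\|^4\le C(j-i)^2$ for $0\le i\le j\le L$.
\item[(ii)] The process $x(\lfloor Nt\rfloor)/\sqrt n$, $0\le t\le\ell$,
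converges in law for the uniform norm. The limit is $\exc$ in the uniform
case, and $\widetilde\exc$ in the symmetrical case.
\item[(iii)] In the uniform case, let
$\varepsilon N\le a<b\le(1-\varepsilon)N$. Any given sequence of steps
between times $a$ and $b$ has probability at most
$C_\varepsilon3^{-(b-a)}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\chi_\pm$ be the character of $V_\pm$, and let $Z\subset K$ be the
centre of $G$. For some $\eta>0$, we have
$|\chi_\pm(u)|\le3\exp(-\eta\,\mathrm{dist}(u,Z)^2)$ on $G$. Hence
\begin{equation}\label{eq:upper}
 \int_K|\chi_+(u)|^k\,du\le C\,3^kk^{-d/2}.
\end{equation}

We begin with the finite-dimensional distributions. Fix times
$0<t_1<\dots<t_r\le\ell$ and traceless Hermitian matrices $A_1,\dots,A_r$.
Put $k_j=\lfloor Nt_j\rfloor$ and $g_j=\exp(\mathrm iA_j/\sqrt n)$. Write
$g^{[k]}$ for the action of $g$ on the first $k$ factors of $V_\sigma$, and
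define
\[
 \Phi_N(A)=\int_K\tr\big(u^{[L]}g_1^{[k_1]}\cdots g_r^{[k_r]}\big)\,du
 =\int_K\ \prod_{k=1}^L\chi_{\sigma_k}\Big(u\prod_{j:\,k_j\ge k}g_j\Big)du.
\]
The integrand is invariant under multiplication of $u$ by $Z$. Near the
identity, substitute $u=\exp(\mathrm iB/\sqrt n)$, and use
\[
 \tfrac13\chi_\pm\big(e^{\mathrm iB/\sqrt n}\big)
 =1-\frac{\tr B^2}{6n}+O(n^{-3/2}).
\]
The bound on $|\chi_\pm|$ allows dominated convergence. We obtain,
uniformly for bounded $A$,
\begin{equation}\label{eq:laplace}
 3^{-L}n^{d/2}\,\Phi_N(A)\longrightarrow
 c_K\int\exp\Big(-\frac12\int_0^\ell
 \tr\Big(B+\sum_{j:\,t_j\ge t}A_j\Big)^2dt\Big)\,dB .
\end{equation}
Here $c_K>0$, and $\mathrm iB$ ranges over the Lie algebra of $K$. Taking
$A=0$ gives
\begin{equation}\label{eq:lower}
 \dim V_\sigma^K=\Phi_N(0)\ge c\,3^LL^{-d/2}.
\end{equation}

Let $Y$ be a standard Brownian motion of traceless Hermitian matrices. The
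integrand in \eqref{eq:laplace} equals
$\E\exp\big(\mathrm i\tr(BY_\ell)+\mathrm i\sum_j\tr(A_jY_{t_j})\big)$. By
Fourier inversion, integrating over $B$ and normalizing has the effect of
conditioning $Y_\ell$ to be orthogonal to all such $B$. The conditioned
process is $H$ in the uniform case and $\widetilde H$ in the symmetrical
case; we write $H$ for both. Thus
\[
 \Phi_N(A)/\Phi_N(0)\longrightarrow
 \E\exp\Big(\mathrm i\sum_j\tr(A_jH_{t_j})\Big).
\]

Now conjugate the $A_j$ by independent Haar-distributed elements
$h_j\in G$, and average. Let $\omega_\lambda$ be the character of
$V_\lambda$ divided by its dimension. The average of $g^{[k]}$ over a
conjugacy class acts on the summand $V_x$ of \eqref{eq:decomp} by the
scalar $\omega_{x(k)}(g)$. So the left side becomes
$\E\prod_j\omega_{x(k_j)}(g_j)$. Kirillov's character formula \cite{Kir}
says that
\[
 \omega_\lambda(e^{\mathrm iA})=J(A)^{-1}\int_G
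 \exp\big(\mathrm i\tr(A\,h(\lambda+\rho)h^{-1})\big)\,dh
\]
for small $A$, where $\rho=(1,1)$ and $J$ is a continuous function,
independent of $\lambda$, with $J(0)=1$. By L\'evy's continuity theorem,
the matrices $h_j(x(k_j)+\rho)h_j^{-1}/\sqrt n$ converge jointly in law to
the matrices $h_jH_{t_j}h_j^{-1}$. Taking eigenvalues gives the
finite-dimensional convergence in (ii). Tightness will follow from (i), by
Kolmogorov's criterion.

To prove (i), we may assume that $k=j-i\le L/2$. Let $n_\mu$ be the
multiplicity of $V_\mu$ in the tensor product of the factors
$i+1,\dots,j$, and let $V'$ be the product of the other factors. The number
of ways to walk from $\lambda$ to $\lambda'$ between times $i$ and $j$ is
$\sum_\mu n_\mu c_{\lambda\mu}^{\lambda'}$, where
$c_{\lambda\mu}^{\lambda'}$ is the multiplicity of $V_{\lambda'}$ in
$V_\lambda\otimes V_\mu$. If this multiplicity is non-zero, then
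$\lambda'-\lambda$ is a weight of $V_\mu$, so
$\|\lambda'-\lambda\|\le\|\mu\|$. Using \eqref{eq:upper} and
\eqref{eq:lower}, we get
\[
 \E\|x(j)-x(i)\|^4
 \le\sum_\mu\|\mu\|^4\,n_\mu
 \frac{\dim(V_\mu\otimes V')^K}{\dim V_\sigma^K}
 \le C\,3^{-k}\sum_\mu\|\mu\|^4\,n_\mu\dim V_\mu .
\]
Taking the trace of the Casimir element shows that the mean of $\|\nu\|^2$
over the weights $\nu$ of $V_\mu$ is
$\frac14\langle\mu,\mu+2\rho\rangle\ge\frac14\|\mu\|^2$. So the mean of
$\|\nu\|^4$ is at least $\frac1{16}\|\mu\|^4$. The right side is therefore
at most a constant times the mean of $\|\nu\|^4$ over the weights of the
$k$-fold tensor product. This is the fourth moment of a sum of $k$
independent bounded centred steps, which is $O(k^2)$.

For (iii), let $n'(\lambda)$ count the walks of the first $a$ steps that
end at $\lambda$, and let $n''(\lambda)$ count the ways to finish the
excursion from $\lambda$ at time $b$. If the given steps have sum $\delta$,
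the number of excursions containing them is at most
\[
 \sum_\lambda n'(\lambda)\,n''(\lambda+\delta)
 \le\Big(\int_G|\chi_+|^{2a}\int_G|\chi_+|^{2(N-b)}\Big)^{1/2}
 \le C_\varepsilon\,3^{N-(b-a)}N^{-4}.
\]
Here we used the Cauchy--Schwarz inequality, orthogonality of characters,
and \eqref{eq:upper}. Now divide by \eqref{eq:lower}.
\end{proof}

\section{Proof of Theorem~\ref{thm:limit}}\label{sec:limit}

Let $x$ be the excursion of $W_N$, and let $z$ be its axis path. By
Proposition~\ref{prop:bij}, $x$ is uniformly random. Choose a
non-decreasing surjection $\tau$ from $[0,1]$ to the times of $z$, which
maps $[\frac jN,\frac{j+1}N)$ to the times arising from $x(j)$ and from the
splitting of the next step. Put $g_N=(z\circ\tau)/\sqrt n$. This is
uniformly within $O(N^{-1/2})$ of $x(\lfloor Nt\rfloor)/\sqrt n$. By
Proposition~\ref{prop:walk}(ii) and Skorokhod's representation theorem, we
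may assume that $g_N\to\exc$ uniformly, almost surely. Then
$D_{g_N}\to D_\exc$ uniformly on $\Delta\times\Delta$, by \eqref{eq:lip}.

By Proposition~\ref{prop:dist}, the metric quotient of $(\Delta,D_{g_N})$
is $\cF(\widehat W_z)$, with distances divided by $\sqrt n$. Two
pseudo-metrics on one set have quotients whose Gromov--Hausdorff distance
is at most half their uniform distance. So these spaces converge to
$\cK(\exc)$. By Proposition~\ref{prop:bij}, we may replace
$\cF(\widehat W_z)$ by $\cF(W_N)$. The one-point interval at $j/N$
represents the face $B_j$, and this gives the second assertion. \qed

\section{Proof of Theorem~\ref{thm:disk}}\label{sec:disk}

We first give a deterministic criterion. We use Moore's theorem \cite{Moo}
in the following form. If a closed equivalence relation on the sphere $S^2$
has at least two classes, and each class is connected and has connected
complement, then the quotient is homeomorphic to $S^2$.

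\begin{lemma}\label{lem:disk}
Let $g$ be continuous, and suppose that the boundary loop of $\cK(g)$ is
injective on $[0,1)$. Then $\cK(g)$ is a closed disk bounded by this loop.
It has a dense open subset that is locally isometric to the hexagonal
plane.
\end{lemma}

\begin{proof}
By \eqref{eq:bilip}, $D_g(I,I')=0$ if and only if
$m(I)=m(I')=m(I\vee I')$. Let $J$ be the largest interval containing $I$ on
which $g\ge m(I)$ in both coordinates. Then the class of $I$ is
\[
 \{I'\subseteq J : m(I')=m(I)\}.
\]
If $I'$ is in this class, so is every interval between $I'$ and $J$. Thus
the class is a compact subset of the plane which is star-shaped about the
point $J$. In particular, it is connected and has connected complement.

Regard $\Delta$ as a subset of $S^2$, and let each point outside $\Delta$
be a class by itself. By Moore's theorem, the quotient is a sphere, and it
contains $\cK(g)$. The two sides $s=0$ and $t=1$ of $\Delta$ lie in the
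class of $[0,0]$. So the image of $\partial\Delta$ is the boundary loop,
which is a Jordan curve $\Gamma$. The image of $S^2\setminus\Delta$ is
open, connected, disjoint from $\Gamma$, and closed in the complement of
$\Gamma$. It is therefore one of the two components of that complement. By
the Schoenflies theorem, $\cK(g)$ is a closed disk bounded by $\Gamma$.

For rational $q$, let $\cK_q$ be the image of the set of intervals
containing $q$. It is compact, and by Lemma~\ref{lem:metric}, $m$ maps it
isometrically into the hexagonal plane. These sets cover
$\cK(g)\setminus\Gamma$. By Baire's theorem, the union of their interiors
in $\cK(g)\setminus\Gamma$ is dense. By invariance of domain, $m$ maps each
of these interiors onto an open set.
\end{proof}

We need some standard facts about Brownian motion. The eigenvalues of a
Hermitian Brownian motion form a Brownian motion conditioned, by a Doob
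transform, to stay in the Weyl chamber \cite{Gra}. A bridge is absolutely
continuous with respect to the motion on any interval ending before its
terminal time. It follows that $\exc(t)\ne0$ for $0<t<1$. It also follows
that, on compact subintervals of $(0,1)$, the increments of $\exc$ are
absolutely continuous with respect to those of a planar Brownian motion
with covariance
$\big(\begin{smallmatrix}2&-1\\-1&2\end{smallmatrix}\big)$. A linear map
that makes this motion standard carries the positive quadrant to a cone of
angle $\pi/3$.

Fix a closed cone of angle less than $\pi/2$. By a theorem of Burdzy
\cite{Bur} and Shimura \cite{Shi}, a standard planar Brownian motion $b$
almost surely has no time $s$ such that $b(u)-b(s)$ lies in the cone for
all $u$ in a right neighbourhood of $s$.

Suppose now that $s<t$ and $D_\exc(s,t)=0$. Then $\exc(t)=\exc(s)$, and
$\exc(u)-\exc(s)$ lies in the positive quadrant for $s\le u\le t$. By the
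facts above, $s=0$, and hence $t=1$. So Lemma~\ref{lem:disk} applies, and
proves (i) and (ii).

The path $\exc$ is H\"older continuous of every order less than $\frac12$.
By \eqref{eq:bilip}, so is the boundary loop, and its image has dimension
at most $2$. Also by \eqref{eq:bilip}, the map $m:\cK(\exc)\to\R^2$ is
Lipschitz. It sends the boundary onto the range of $\exc$, which has
dimension $2$, as the range of planar Brownian motion does. So the boundary
has dimension exactly $2$. The rest of the disk is covered by countably
many sets $\cK_q$, each of dimension at most $2$. This proves (iii).

Finally, the set of webs with $N$ boundary sources is closed under rotation
and reflection. The last assertion of the theorem now follows from
Theorem~\ref{thm:limit}. \qed

\section{Proof of Theorem~\ref{thm:area}}

We count the crossings between arcs, first for a walk with independent
steps, and then for the excursion. Extend $\sigma$ arbitrarily to a word
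indexed by $\Z$. The \emph{free walk} $\xi$ has independent steps, the
$j$th being uniform in $\Sigma_{\sigma_j}$. For either sign, each
coordinate of a step is uniform in $\{-1,0,1\}$, and the covariance of the
step is $\frac13\big(\begin{smallmatrix}2&-1\\-1&2\end{smallmatrix}\big)$.

For $x$ or $\xi$, define arcs of colour $i$ by matching the up and down
steps of the $i$th coordinate, as in Section~\ref{sec:webs}. Let
$\cross(a,b)$ be the number of pairs of arcs whose ends are four distinct,
interlacing steps, all between times $a$ and $b$. This number depends only
on the steps between $a$ and $b$. We write $\|\cdot\|_2$ for the $L^2$
norm of a random variable.

\begin{lemma}\label{lem:blocks}
Let $a=a_0<a_1<\dots<a_k=b$. For both $x$ and $\xi$,
\[
 \Big\|\cross(a,b)-\sum_{j=1}^k\cross(a_{j-1},a_j)\Big\|_2
 \le C(b-a)\log(2k).
\]
In particular, $\|\cross(a,b)\|_2\le C(b-a)\log(2(b-a))$.
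\end{lemma}

\begin{proof}
Let $\osc$ be the largest oscillation of a coordinate on $[a,b]$. Consider
only arcs within $[a,b]$. At most $\osc$ arcs of each colour pass over a
given time. So each arc is crossed by at most $2\osc$ others. If a crossing
pair lies in neither $[a,a']$ nor $[a',b]$, one of its arcs passes over
$a'$. Hence
\[
 0\le\cross(a,b)-\cross(a,a')-\cross(a',b)\le4\osc^2.
\]
The bound in Proposition~\ref{prop:walk}(i) also holds for $\xi$. By dyadic
chaining, it gives $\E\osc^4\le C(b-a)^2$. This proves the case $k=2$.

In general, bisect the list of blocks repeatedly. There are
$\lceil\log_2k\rceil$ rounds, and the intervals cut in one round are
disjoint, so each round contributes at most $C(b-a)$. For the last
assertion, take blocks of length $1$.
\end{proof}

\begin{lemma}\label{lem:ruin}
Start the free walk at $(1,y)$, and let $p_y$ be the probability that its
second coordinate reaches $0$ before its first does. Then
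$y\,p_y\to3\sqrt3/(2\pi)$ as $y\to\infty$, uniformly in $\sigma$. The same
holds with the coordinates exchanged.
\end{lemma}

\begin{proof}
Fix a small $\varepsilon>0$, and put $k=\lceil\varepsilon y\rceil$ and
$\delta=\varepsilon^{1/3}$. Stop the walk when its first coordinate is $0$
or $k$. It stops at $k$ with probability $1/k$, and the expected stopping
time is $\frac32(k-1)$. By Doob's inequality, the second coordinate moves
by more than $\delta y$ during this time with probability at most
$k/(\delta y)^2=O(\delta/y)$.

Now start the walk at $(k,y')$, where $|y'-y|\le\delta y$. We compare it
with Brownian motion, by Donsker's theorem. The linear map that makes the
motion standard carries the quadrant to a cone of angle $\pi/3$, in which
exit probabilities are linear in the angle. So the second coordinate
reaches $0$ first with probability
\[
 \frac3\pi\arctan\frac{\sqrt3\,k}{2y'+k}+o(1)
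 =\frac{3\sqrt3}{2\pi}\,\varepsilon\,(1+O(\delta))+o(1).
\]
Combining these estimates gives $y\,p_y=3\sqrt3/(2\pi)+O(\delta)+o(1)$ as
$y\to\infty$. Finally, let $\varepsilon\to0$.
\end{proof}

\begin{lemma}\label{lem:lln}
For the free walk, $\cross(0,L)/(L\log L)\to\kappa:=\sqrt3/(2\pi)$ in
probability, uniformly in $\sigma$.
\end{lemma}

\begin{proof}
We first compute the expected number of crossing pairs in which the arc of
colour $2$ begins first. With probability $\frac13$, step $i$ opens an arc
$\alpha$ of colour $1$. Condition on this event; the step then opens no arc
of colour $2$. For $y\ge1$, consider the arc $\beta$ of colour $2$ that
closes when $\xi_2$ first reaches $\xi_2(i)-y$ after time $i$. These are
all the arcs of colour $2$ that pass over step $i$. The arc $\beta$ closes
before $\alpha$ with probability $p_y$, computed for the word that follows
position $i$. By Lemma~\ref{lem:ruin}, $p_y=O(1/y)$.

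The position where $\beta$ opens is determined by the steps up to $i$, and
so is independent of the later steps. By the reflection principle, $\beta$
opens before time $0$ with probability $O(y/\sqrt i)$. By Doob's
inequality, it opens after time $0$ with probability $O(L/y^2)$. Also,
$\alpha$ closes after time $L$ with probability $O((L-i+1)^{-1/2})$. The
expected number of these pairs within $[0,L]$ is therefore
\[
 \frac13\sum_{i=1}^L\bigg(\sum_{y\le\sqrt L}
 \Big(p_y+O\big(i^{-1/2}+(L-i+1)^{-1/2}\big)\Big)
 +\sum_{y>\sqrt L}O(L/y^3)\bigg).
\]
The error terms sum to $O(L)$, and by Lemma~\ref{lem:ruin} the main term is
$(\kappa/2+o(1))L\log L$. The pairs in which the arc of colour $1$ begins
first are counted in the same way. Hence
$\E\cross(0,L)=(\kappa+o(1))L\log L$.

Now cut $[0,L]$ into $k=\lfloor\log L\rfloor$ blocks of nearly equal
length. The crossing numbers of the blocks are independent, and their sum
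has mean $(\kappa+o(1))L\log L$. By Lemma~\ref{lem:blocks}, the standard
deviation of the sum is $O(L\log L/\sqrt k)$, and the sum differs from
$\cross(0,L)$ by $O(L\log\log L)$ in $L^2$. The result follows.
\end{proof}

We can now prove the theorem. For the excursion $x$ and fixed
$0\le s<t\le1$, we claim that
\begin{equation}\label{eq:lln}
 \frac{\cross(\lfloor Ns\rfloor,\lfloor Nt\rfloor)}{N\log N}
 \longrightarrow\kappa\,(t-s)
\end{equation}
in probability. If $0<s<t<1$, this follows from Lemma~\ref{lem:lln} and
Proposition~\ref{prop:walk}(iii). In general, cut off blocks of length
$\varepsilon N$ at both ends. By Lemma~\ref{lem:blocks}, this changes the
numerator by $O(\varepsilon N\log N+N)$ in $L^2$. Letting
$\varepsilon\to0$ proves the claim.

The arcs of the axis path $z$ are those of $x$, together with some short
arcs that lie within one step of $x$ and have one crossing each. At most
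$N$ pairs of arcs of $x$ share an end. So the arcs of $z$ have
$\cross(0,N)+O(N)$ crossings. Each crossing gives two vertices of
$\widehat W_z$, and only $O(N)$ forks are removed. Hence $W_N$ has
$2\cross(0,N)+O(N)$ vertices. The first assertion follows from
\eqref{eq:lln}.

The number of faces of $\widehat W_z$ is one more than the number of arcs
plus the number of crossings. The face just under the crossing of $\alpha$
and $\beta$ determines them, since they are the innermost arcs of each
colour above it. So, with $O(N)$ exceptions, the faces of $W_N$ correspond
bijectively to the pairs counted by $\cross(0,N)$.

Fix $k$, and cut $[0,N]$ into $k$ blocks of nearly equal length. By
\eqref{eq:lln}, each block accounts for a fraction $1/k+o(1)$ of the faces.
By \eqref{eq:naive}, a face from the block $[a,b]$ is within distance
$C(\osc+1)$ of $B_a$, where $\osc$ is the oscillation of $x$ on that block.
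Let $N\to\infty$ and then $k\to\infty$. By Theorem~\ref{thm:limit} and the
continuity of $\exc$, the rescaled distance between two uniform faces
converges in law to $D_\exc(\theta,\theta')$, where $\theta$ and $\theta'$
are uniform and independent of each other and of $\exc$. By the rotation
invariance in Theorem~\ref{thm:disk}, this has the law of
\[
 D_\exc(0,\theta)=|\exc(\theta)|=\spr(H_\theta).
\]
Since $H_t$ has the law of $\sqrt{t(1-t)}\,A$, the proof is complete. \qed

\section{Proof of Theorem~\ref{thm:sym}}

Reflection of a web corresponds to evacuation of its tableau \cite{PP}. For
a rectangle, evacuation rotates the tableau by a half turn and reverses the
order of the entries. So a web is symmetrical if and only if $x(N-j)$ is
$x(j)$ with its coordinates exchanged, for all $j$. The first half of $x$
is then a uniformly random walk of length $N/2$ that ends on the diagonal.
This is the symmetrical case of Section~\ref{sec:walks}, and the argument
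of Section~\ref{sec:limit} proves the convergence.

The facts about $\exc$ used in Section~\ref{sec:disk} hold for
$\widetilde\exc$ on $(0,\frac12)$, and $\widetilde\exc(\frac12)\ne0$ almost
surely. Suppose that $s<t$ and $D_{\widetilde\exc}(s,t)=0$. By symmetry,
the pair $(1-t,1-s)$ is also at distance zero, so we may assume that
$s<\frac12$. As before, this forces $s=0$ and $t=1$. The proofs of
(i)--(iii) now apply without change.

To find the width, we use folding. Put $L=N/2$ and
$h_j=\webdist(B_j,B_{N-j})$. Folding is a bijection from self-evacuating
tableaux to domino tableaux of the same shape \cite{vL}. By
\cite[Theorem 1.2]{PW}, the $(L+1-j)$th domino of the folded tableau lies
in rows
\[
 (1,1),\quad(1,2),\quad(2,2),\quad(2,3),\quad(3,3)
\]
when $h_{j-1}-h_j$ equals $2,1,0,-1,-2$, respectively. Since $h_L=0$, it
follows that $h_j=\mu_1-\mu_3$, where $\mu$ is the shape formed by the
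first $L-j$ dominoes.

Adding a domino increases one element of the set
$\{\mu_1+2,\mu_2+1,\mu_3\}$ by $2$, and keeps the three elements distinct.
So we can write this set as
\[
 \{2\zeta_1+2,\ 2\zeta_2,\ 2\zeta_3+1\},\qquad\zeta_1\ge\zeta_2 .
\]
A uniform domino tableau becomes a uniform walk $\zeta$ from $(0,0,0)$ to
$(\frac n2,\frac n2,\frac n2)$, which increases one coordinate at each step
and keeps $\zeta_1\ge\zeta_2$. At time $L-j$, we have
\[
 h_j=2\big(\max_i\zeta_i-\min_i\zeta_i\big)+O(1).
\]

The walks $\zeta$ index the trivial summands in the analogue of
\eqref{eq:decomp} for the group $G_0$ acting on $V_+^{\otimes L}$.
Kirillov's formula holds for every compact connected group. So the
computation of finite-dimensional distributions in
Proposition~\ref{prop:walk} applies with both $G$ and $K$ replaced by
$G_0$. It shows that the centred coordinates of
$\zeta(\lfloor Nt\rfloor)/\sqrt n$ converge to the eigenvalues of a
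Brownian bridge of duration $\frac12$ in the block-diagonal traceless
Hermitian matrices. This bridge has the law of $\widetilde H^0$, and is
invariant under time reversal. Hence the finite-dimensional distributions
of $h_{\lfloor Nt\rfloor}/\sqrt n$ converge to those of
$2\spr(\widetilde H^0_t)$. They also converge to those of
$D_{\widetilde\exc}(t,1-t)$. Both processes are continuous, so they have
the same law. \qed

\section{Concluding remarks}

Euler's formula shows that all but $O(N)$ faces of any web are hexagons. By
Theorem~\ref{thm:area}, a typical face of a random web is therefore a
hexagon. On the other hand, the proof of that theorem shows that a typical
face is at distance $o(\sqrt N)$ from the boundary. Since all scales
contribute equally to the area, we expect this distance to be
$N^{\theta/2+o(1)}$, with $\theta$ uniform on $[0,1]$. We have not proved
this.

The invariance in Theorem~\ref{thm:disk} is the limiting form of the
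statement that promotion preserves the uniform measure on tableaux.
Likewise, the identity in Theorem~\ref{thm:sym} is a limiting form of
folding. Both are statements about Hermitian Brownian motion alone, and it
would be interesting to have proofs that do not pass through webs.

Our results are confined to $\fsl_3$. The method of
Section~\ref{sec:walks} is not special to this case, but
Proposition~\ref{prop:dist} is. Kuperberg's webs of types $B_2$ and $G_2$
have Weyl chambers of angles $\pi/4$ and $\pi/6$, so we expect their limits
to be disks as well. For $\fsl_4$, the natural objects are the hourglass
plabic graphs of \cite{GPPSS}, where one tableau corresponds to a whole
class of graphs related by local moves. Does the union of the graphs in a
random class have a three-dimensional scaling limit?

\end{document}
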